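\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\e}{\epsilon}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cU}{{\mathcal U}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Multiply quantized vortices]{Dynamics of multiply quantized vortices for the Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct solutions of the planar Gross--Pitaevskii equation whose vortices have degrees of modulus greater than one and which obey the point vortex law as the core size $\e$ tends to zero. Such vortices are saddle points of the energy, and earlier derivations of the law are restricted to degree $\pm1$. Our one hypothesis is that the radial vortices involved are nondegenerate, which is true when $|d|\le 3$. Any initial data close to a product of radial vortices can be corrected, within a fixed finite-dimensional space, so that the solution stays close to such a product, down to the scale of the cores, on any given time interval without collisions. We also show that the hypotheses which determine the motion of vortices of degree one fail to do so in degree three.
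\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the limit $\e\to0$ for solutions of
\begin{equation}
i\partial_t u+\Delta u+\frac1{\e^2}(1-|u|^2)u=0,\qquad u:\R^2\times\R\to\C,
\tag*{$GP_\e$}
\end{equation}
that carry vortices of higher degree. For every integer $d\neq0$ the equation has a stationary solution $V_d(x/\e)$, where $V_d=f_d(r)e^{id\theta}$. The matched asymptotics of Neu \cite{Neu} lead one to expect solutions that remain close to a product
\begin{equation}
U_a(x)=\prod_{k=1}^n V_{d_k}\Big(\frac{x-a_k}{\e}\Big),
\label{ansatz}
\end{equation}
with centers moving according to the point vortex system
\begin{equation}
\dot a_k=\cK_k(a):=2\sum_{l\ne k}d_l\,\frac{(a_k-a_l)^\perp}{|a_k-a_l|^2}.
\label{ode}
\end{equation}

When every $d_k=\pm1$, the law \eqref{ode} was proved by Colliander and Jerrard \cite{CJ} and by Lin and Xin \cite{LX}. It was made quantitative by Jerrard and Spirn \cite{JSp} and extended to the plane by Bethuel, Jerrard and Smets \cite{BJS}. More recently del Pino, Juneman and Musso \cite{PJM} constructed solutions of the form \eqref{ansatz}, with precise error terms, again for $d_k=\pm1$. All of these works depend on the minimality of $V_{\pm1}$. For the parabolic equation, vortices of higher degree were treated by Bethuel, Orlandi and Smets \cite{BOS}. For $GP_\e$ we know of no rigorous result on their motion.

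The obstacle is that $V_d$ is a saddle point of the energy when $|d|\ge2$ \cite{Mi,OS}. Doubly quantized vortices are seen to split in Bose--Einstein condensates \cite{Shin}, and computations show exponentially growing modes \cite{AS}. Such modes act on the time scale $\e^2$, while \eqref{ode} acts on the time scale $1$. Moreover, a core that begins to split releases energy, so conservation of energy no longer prevents the emission of sound.

We make one assumption. Call the degree $d$ \emph{nondegenerate} if every bounded solution of the stationary equation linearized at $V_d$ is a real linear combination of $iV_d$, $\partial_1V_d$ and $\partial_2V_d$. This is classical for $|d|=1$ \cite{Mi,PFK}. It was proved for $|d|=2,3$ by del Pino, Liu, Musso, Wei and Yang \cite{PLMWY}, and we include a short proof for $|d|=2$. See Rens \cite{Rens} for a computer-assisted study of the degrees four through eight. We do not know whether every degree is nondegenerate.

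The paper is arranged as follows.

Section 2 fixes notation and collects the conservation laws.

Section 3 studies a single core. We show that the negative directions of the energy are exactly accounted for by exponentially growing and decaying modes. The tools are Pontryagin's theorem on indefinite forms and an ODE argument that excludes neutral eigenvalues.

Section 4 proves that the energy is coercive near \eqref{ansatz} once the amplitudes of these modes are controlled. Here we use the splitting of Lassoued and Mironescu \cite{LM}, and we treat the far field along the lines of the degree one estimate of Gravejat, Pacherie and Smets \cite{GPS}.

Section 5 bounds the error in \eqref{ode} by the square of the distance to \eqref{ansatz}. This follows the method of Colliander and Jerrard \cite{CJ}, as does the Gronwall argument that couples this bound to the conservation of energy.

Section 6 contains the main results. The growing modes are removed by a topological shooting argument of the kind used for unstable solitons by C\^ote, Martel and Merle \cite{CMM}.

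The outcome is Theorem \ref{main}. For nondegenerate degrees, and so in particular whenever all $|d_k|\le3$, every collision-free solution of \eqref{ode} on a compact time interval is followed by solutions of $GP_\e$ of the form \eqref{ansatz}. Each core remains close to $V_{d_k}$ on the scale $\e$. Theorem \ref{burst} shows that some selection of the data is unavoidable: a vortex of degree three with the natural energy can burst at once into three vortices.

\section{Notation and identities}

We identify $\C$ with $\R^2$ and write $z\cdot w=\Re(\bar zw)$, $x^\perp=(-x_2,x_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The current, Jacobian and energy density of $u$ are
\[
j(u)=(iu)\cdot\nabla u,\qquad Ju=\tfrac12\curl j(u),\qquad
e_\e(u)=\tfrac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4\e^2}.
\]

The profile $f=f_d=f_{-d}$ solves
\[
f''+\frac{f'}r-\frac{d^2}{r^2}f+(1-f^2)f=0,\qquad f(0)=0,\quad f(\infty)=1.
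\]
It is known \cite{HH} that $f'>0$, that $f/r^{|d|}$ is a positive analytic function of $r^2$, and that $1-f^2=d^2r^{-2}+O(r^{-4})$ and $f'=O(r^{-3})$ at infinity. The function $\lambda=rf'/f$ satisfies
\begin{equation}
r\lambda'=d^2-\lambda^2-r^2(1-f^2),\qquad 0<\lambda<|d|,\qquad \lambda^2+r^2\ge d^2.
\label{lambda}
\end{equation}
The upper bound holds because $(r^{2|d|+1}(f/r^{|d|})')'<0$. For the last inequality, note that $\lambda'>0$ wherever it fails. The failure would then persist and grow as $r\downarrow0$, whereas $\lambda(0)=|d|$.

Fix nonzero integers $d_1,\dots,d_n$. A configuration $a$ is an $n$-tuple of distinct points, and $|a-b|=\max_k|a_k-b_k|$. We put
\[
r_k=|x-a_k|,\qquad f_k=f_{d_k}(r_k/\e),\qquad v_k=d_k\frac{(x-a_k)^\perp}{r_k^2},
\]
\[
\rho=\prod_kf_k,\qquad v=\sum_kv_k,\qquad H_a=\prod_k\Big(\frac{x-a_k}{r_k}\Big)^{d_k}.
\]
Thus $U_a=\rho H_a$ and $j(H_a)=v$. The system \eqref{ode} conserves
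\[
W(a)=-\pi\sum_{k\ne l}d_kd_l\log|a_k-a_l|.
\]

Let $\cU$ be the union over all configurations $\alpha$ of the spaces $U_\alpha+H^2(\R^2)$. For $u\in\cU$ define
\[
E(u)=\lim_{R\to\infty}\Big(\int_{B_R}e_\e(u)-\pi\Big(\sum_kd_k\Big)^2\log R\Big).
\]
By Bethuel and Smets \cite{BS}, $GP_\e$ is globally well posed in $U_\alpha+H^1$ and conserves $E$. As usual, $H^2$ regularity persists and the solution depends continuously on the data in $U_\alpha+H^2$.

There are constants $c_d$ such that, uniformly on compact sets of configurations,
\begin{equation}
E(U_a)=\sum_k\big(\pi d_k^2|\log\e|+c_{d_k}\big)+W(a)+o(1).
\label{EU}
\end{equation}
Indeed, for $r_k<\sqrt\e$ the density $e_\e(U_a)$ differs from that of the $k$-th factor by $O(1/r_k)$. Outside these discs it equals $\frac12|v|^2+O(\sum_k\e^2r_k^{-4})$, and the integral of $\frac12|v|^2$ is computed as in \cite{BBH}.

Solutions of $GP_\e$ satisfy
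\begin{equation}
\partial_t(|u|^2-1)=-2\dv j(u).
\label{mass}
\end{equation}
If $\eta(x,t)$ is smooth with compact support in $x$, and $X=\nabla^\perp\eta$, they also satisfy the Jacobian identity of \cite{CJ},
\begin{equation}
\frac d{dt}\int\eta\,Ju=\int\partial_t\eta\,Ju-\int\nabla X:(\nabla u\otimes\nabla u).
\label{jac}
\end{equation}
Here $\nabla u\otimes\nabla u$ has entries $\partial_pu\cdot\partial_qu$. If $\eta$ is affine near $a_k$ and vanishes near the other points, then
\begin{equation}
-\int\nabla X:(v\otimes v)=\pi d_k\nabla\eta(a_k)\cdot\cK_k(a).
\label{force}
\end{equation}
To see this, use that $v\otimes v-\frac12|v|^2I$ is divergence free away from the points. Integrate by parts outside a small disc about $a_k$, on which $v=v_k+\frac12\cK_k(a)+O(r_k)$. Only the cross terms survive as the disc shrinks.

Finally we define the distance to \eqref{ansatz}. Given $u\in\cU$, a configuration $a$ and phases $\gamma\in\R^n$, let
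\[
w_k(y)=e^{-i\gamma_k}u(a_k+\e y)-V_{d_k}(y),\qquad y\in\R^2,
\]
and let $\psi=u/U_a$ on $\Omega=\R^2\setminus\bigcup_kB_\e(a_k)$. Note that $\psi\to1$ uniformly at infinity. We set
\[
D(u;a,\gamma)^2=\sum_k\|w_k\|_{H^1(B_2)}^2+\int_\Omega|\nabla\psi|^2+\frac{(1-|\psi|^2)^2}{\e^2}.
\]
For fixed $\e$ this is finite and continuous in $(u,a,\gamma)$. With a suitable choice of phases, $D(U_a;a,\gamma)=O(\e)$.

\section{Structure of the core}

In this section $V=V_d$ with $d\ge1$. Let
\[
\cL w=-\Delta w-(1-f^2)w+2(V\cdot w)V,\qquad \cA=-i\cL,\qquad \{w,\varphi\}=\int w\cdot i\varphi.
\]
The linearization of $GP_1$ at $V$ is $\partial_tw=\cA w$, and
\[
\{\cA w,\varphi\}=-\{w,\cA\varphi\}=-\int w\cdot\cL\varphi .
\]

Write $\phi=w/V$. Let $\cX$ consist of those $w\in H^1_{\rm loc}(\R^2)$ for which $\nabla\phi$ and $\Re\phi$ are square integrable on $\{r>1\}$. On $\cX$ we define
\begin{align*}
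\cQ(w)={}&\int_{B_1}|\nabla w|^2-(1-f^2)|w|^2+2(V\cdot w)^2\;-\lambda(1)\int_{\partial B_1}|w|^2\\
&+\int_{r>1}f^2|\nabla\phi|^2+2f^4(\Re\phi)^2+\frac{4df^2}{r^2}\Re\phi\;\partial_\theta\Im\phi .
\end{align*}
For $w\in C_c^\infty$ this equals $\int w\cdot\cL w$. The Morse index of $V$ is the largest real dimension of a subspace on which $\cQ$ is negative definite.

\begin{proposition}\label{linear}
Let $d$ be nondegenerate. There are real vector spaces $Y^+$ and $Y^-$ of real-analytic functions, each of finite dimension equal to the Morse index of $V$, with the following properties.

(i) Their elements decay exponentially together with their derivatives, and are $\{\,,\}$-orthogonal to $iV$, $\partial_1V$ and $\partial_2V$.

(ii) $\cA Y^\pm= Y^\pm$, and the spectrum of $\cA$ on $Y^\pm$ lies in $\{\pm\Re>0\}$.

(iii) If $w\in\cX$, $\cQ(w)\le0$ and $\{w,\varphi\}=0$ for all $\varphi\in Y^++Y^-$, then $w$ is a real linear combination of $iV$, $\partial_1V$ and $\partial_2V$.
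\end{proposition}

Complex conjugation, which exchanges $Y^+$ and $Y^-$, gives the same statement for $d<0$.

\begin{proof}
1. Expand $w\in\cX$ as
\[
w=V\phi_0(r)+e^{id\theta}\sum_{m\ge1}\big(h_1^m(r)e^{im\theta}+\overline{h_2^m(r)}\,e^{-im\theta}\big).
\]
Parseval's identity and an integration by parts give $\cQ(w)=2\pi\sum_{m\ge0}Q_m$. Here
\[
Q_0=\int_0^\infty\big(f^2|\phi_0'|^2+2f^4(\Re\phi_0)^2\big)r\,dr,
\]
and for $m\ge1$ and $h=(h_1,h_2)=h^m$,
\begin{align*}
Q_m(h)=\int_0^\infty\Big(|h'|^2&+\frac{(d+m)^2|h_1|^2+(d-m)^2|h_2|^2}{r^2}\\
&-(1-f^2)|h|^2+f^2|h_1+h_2|^2\Big)r\,dr .
\end{align*}
Let $X_m$ be the complex Hilbert space whose squared norm is this integral with $-(1-f^2)$ replaced by $(1+r^2)^{-1}$. Then $h^m\in X_m$. The space $C_c^\infty(0,\infty)^2$ is dense in $X_m$; when $m=d$ one uses a logarithmic cutoff at the origin.

Let $L_m$ be the differential operator of $Q_m$, and let $\sigma={\rm diag}(1,-1)$. In the mode $m$, the operator $\cL$ acts as $L_m$ and multiplication by $i$ acts as $i\sigma$. Hence $\cA$ acts as $-i\sigma L_m$.

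For large $r$ the zero order terms of $Q_m$ are
\[
r^{-2}\big(m^2|h|^2+2dm(|h_1|^2-|h_2|^2)\big)+f^2|h_1+h_2|^2+O(r^{-4})|h|^2 .
\]
Since $\big||h_1|^2-|h_2|^2\big|\le2|h|\,|h_1+h_2|$, the form $Q_m(h)+C\int_0^R|h|^2r\,dr$ is equivalent to $\|h\|_{X_m}^2$ when $R$ and $C$ are large. So $Q_m$ is a compact perturbation of a coercive form. It has finite negative index $n_m$, and
\begin{equation}
\begin{gathered}
\text{if $\|h_N\|_{X_m}=1$, $Q_m(h_N)\le0$ and $h_N\rightharpoonup h$,}\\
\text{then $h\ne0$ and $Q_m(h)\le0$.}
\end{gathered}
\label{compact}
\end{equation}

2. The modes outside the range $2\le m\le2d-2$ are handled as in \cite{Mi,OS,PFK}. Clearly $Q_0\ge0$, with equality only for multiples of $iV$. The pair $g=(f'-df/r,\,f'+df/r)$ corresponds to $2\partial_1V$. It solves $L_1g=0$, and $g_1<0<g_2$ by \eqref{lambda}. For $h=(p_1g_1,p_2g_2)$ it follows that
\[
Q_1(h)\ge\int_0^\infty\big(g_1^2|p_1'|^2+g_2^2|p_2'|^2+f^2|g_1g_2|\,|p_1-p_2|^2\big)r\,dr .
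\]
This is an identity for compactly supported $h$, and extends by density and Fatou's lemma. So $Q_1\ge0$, with equality only for the translations. If $m\ge\max(2,2d-1)$, then $Q_m(h)\ge Q_1(h)+\int|h_1|^2r^{-1}dr$, and hence $Q_m$ is positive definite.

3. Now let $2\le m\le2d-2$. An element of the kernel of $Q_m$ gives a bounded solution of $\cL w=0$, so by hypothesis the kernel is trivial. Consequently every subspace on which $Q_m\le0$ has dimension at most $n_m$.

Choose increasing finite-dimensional spaces $Z_N$ whose union is dense in $C_c^\infty(0,\infty)^2$. For large $N$ the form $Q_m$ is nondegenerate on $Z_N$, with index $n_m$. Define $K_N:Z_N\to Z_N$ by
\[
Q_m(K_Nh,g)=\int_0^\infty(h_1\bar g_1-h_2\bar g_2)\,r\,dr\qquad(g\in Z_N).
\]
This operator is self-adjoint for $Q_m$. By the finite-dimensional case of Pontryagin's theorem \cite{Pon,GLR}, it has an invariant subspace $S_N$ of dimension $n_m$ on which $Q_m\le0$ and on which its spectrum lies in $\{\Im\ge0\}$.

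The restrictions of $K_N$ to $S_N$ are uniformly bounded. Otherwise there are unit vectors $h_N\in S_N$ with $\|K_Nh_N\|\to\infty$. By \eqref{compact}, a subsequence of $K_Nh_N/\|K_Nh_N\|$ would then converge weakly to a nonzero element of the kernel of $Q_m$.

Pass to a subsequence along which orthonormal bases of $S_N$ converge weakly and the matrices of $K_N$ in these bases converge. By \eqref{compact} the limiting vectors span a space $S$ of dimension $n_m$ on which $Q_m\le0$. We also obtain $K:S\to S$ with $L_mKh=\sigma h$, so $K$ is invertible. Thus $S$ is invariant under $\sigma L_m$, and the eigenvalues $\omega$ of $\sigma L_m$ on $S$ satisfy $\omega\ne0$ and $\Im\omega\le0$. By Lemma \ref{embedded} below none of them is real. Hence $\Im\omega<0$.

4. As $r\to\infty$, the equation $L_mh=\omega\sigma h$ takes the form
\begin{equation}
(\sqrt r\,h)''=\big(M+O(r^{-2})\big)\sqrt r\,h,\qquad
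M=\begin{pmatrix}1-\omega&1\\1&1+\omega\end{pmatrix}.
\label{asym}
\end{equation}
The eigenvalues $1\pm\sqrt{1+\omega^2}$ of $M$ avoid $(-\infty,0]$ when $\omega\notin\R$. The first order system satisfied by a Jordan basis of $S$ is therefore asymptotically hyperbolic, and its polynomially bounded solutions decay exponentially. The functions on $\R^2$ that correspond to $S$ lie in $H^1_{\rm loc}$. They solve an elliptic system with analytic coefficients away from the origin, and hence also across it. So they are analytic.

The conjugate space $\bar S$ has the same properties with $\Im\omega>0$, and so $S\cap\bar S=0$. We let $Y^-$ be the sum over $m$ of the spaces $S$, and $Y^+$ the sum of the spaces $\bar S$. Then (i) and (ii) hold, the orthogonality because only modes $m\ge2$ occur.

5. Let $w$ satisfy the orthogonality conditions in (iii). By (ii), $\int w\cdot\cL\varphi=0$ for $\varphi\in Y^\pm$. So for $2\le m\le 2d-2$ the component $h^m$ is $Q_m$-orthogonal to $S$ and to $\bar S$. If $Q_m(h^m)\le0$, then $Q_m\le0$ on $S+\C h^m$, which forces $h^m\in S$. In the same way $h^m\in\bar S$, and so $h^m=0$. Together with Step 2 this proves (iii).
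\end{proof}

We now prove the lemma used in Step 3. It does not require nondegeneracy.

\begin{lemma}\label{embedded}
Let $2\le m\le2d-2$ and $\omega\in\R\setminus\{0\}$. If $h\in X_m$ and $L_mh=\omega\sigma h$, then $h=0$.
\end{lemma}

\begin{proof}
1. Suppose $h\ne0$. By elliptic regularity in $\R^2$, $h_1=O(r^{d+m})$ and $h_2=O(r^{|d-m|})$ at the origin, with corresponding bounds for the derivatives.

Apply Levinson's theorem \cite{CL} to \eqref{asym}. There is a basis consisting of one exponentially growing solution, one exponentially decaying solution, and two oscillating solutions of size $r^{-1/2}$. Since $h'\in L^2(r\,dr)$, $h$ is a multiple of the decaying one. We may therefore assume that $h$ is real, that $h_1>0$ near infinity, and that $h_2/h_1\to\omega+\sqrt{1+\omega^2}$.

Put $A=h_1/f$, $B=h_2/f$, $G=2dm/r^2-\omega$ and $\Delta_f=(rf^2)^{-1}\partial_r\,rf^2\partial_r$. Then
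\begin{equation}
\begin{aligned}
\Delta_fA&=(m^2/r^2+G)A+f^2(A+B),\\
\Delta_fB&=(m^2/r^2-G)B+f^2(A+B).
\end{aligned}
\label{AB}
\end{equation}

2. Let $r_c$ be the zero of $G$ if $\omega>0$, and let $r_c=0$ if $\omega<0$. The functions $\Sigma=A+B$ and $\Theta=({\rm sgn}\,\omega)(B-A)$ are positive near infinity. For $r>r_c$ they satisfy
\[
\Delta_f\Sigma=(m^2/r^2+2f^2)\Sigma+|G|\Theta,\qquad
\Delta_f\Theta=(m^2/r^2)\Theta+|G|\Sigma .
\]
We also have $\Delta_fr^{-m}<m^2r^{-m-2}$. On any interval $(r_0,\infty)\subset(r_c,\infty)$ where $\Sigma,\Theta>0$, the Wronskian $f^2r^{-m}(r\Sigma'+m\Sigma)$ therefore increases to zero, and likewise for $\Theta$. It follows that on all of $(r_c,\infty)$
\begin{equation}
\Sigma>0,\qquad\Theta>0,\qquad r\Sigma'<-m\Sigma,\qquad r\Theta'<-m\Theta .
\label{outer}
\end{equation}
If $\omega<0$, this gives $A=\frac12(\Sigma+\Theta)\ge cr^{-m}$ near the origin, contrary to Step 1. So $\omega>0$. Set
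\[
\vartheta=|d-m|/d,\qquad \mu=1-\vartheta^2=(2dm-m^2)/d^2\in(0,1].
\]

3. Suppose that $\omega\ge\mu$, and let $P=\vartheta^2d^2/r^2-1+f^2+\omega$. By \eqref{lambda},
\[
-\frac{\Delta f^\vartheta}{f^\vartheta}+P
=\omega-(1-\vartheta)(1-f^2)-\vartheta(1-\vartheta)\frac{d^2-\lambda^2}{r^2}\ge\omega-\mu\ge0 .
\]
Picone's identity then gives
\[
I:=\int_0^{r_c}(h_2'^2+Ph_2^2)\,r\,dr\ge\vartheta\lambda(r_c)h_2(r_c)^2 .
\]
Multiply the two equations by $rh_1$ and $rh_2$ and integrate over $(0,r_c)$. Using \eqref{outer}, we find
\begin{align*}
I+\int_0^{r_c}&f^2\big(A'^2+(m^2/r^2+G)A^2+f^2\Sigma^2\big)r\,dr\\
&=\big[rf^2(AA'+BB')+\lambda h_2^2\big]_{r=r_c}\le(\lambda(r_c)-m)h_2(r_c)^2 .
\end{align*}
But $\vartheta\lambda\ge\lambda-m$, because $(1-\vartheta)d\le m$. Since $G>0$ on $(0,r_c)$, the functions $A$ and $\Sigma$ must vanish there, a contradiction.

4. Suppose finally that $0<\omega<\mu$. The Frobenius solution with the largest exponent at the origin has the form
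\[
\tilde h_1=r^{d+m}(1+O(r^2)),\qquad \tilde h_2=cr^{3d+m+2}(1+O(r^2)),\qquad c>0.
\]
Let $(\tilde A,\tilde B)=\tilde h/f$. We claim that $\tilde A$, $\tilde B$ and $\tilde B'$ are positive on $(0,\infty)$.

First let $r\le r_c$. By \eqref{AB}, the ratio $q=\tilde B/\tilde A$ solves
\[
(rf^2\tilde A^2q')'=rf^2\tilde A^2\big(f^2(1-q^2)-2Gq\big).
\]
Hence $\mathcal G=\frac12q'^2+Gq^2-f^2(q-q^3/3)$ satisfies $\mathcal G(0+)=0$ and
\[
\mathcal G'=-\frac{(rf^2\tilde A^2)'}{rf^2\tilde A^2}\,q'^2+G'q^2-(f^2)'(q-q^3/3).
\]
As long as $0<q<\sqrt3$, the first equation in \eqref{AB} keeps $\tilde A$ positive and increasing, and so $\mathcal G$ is negative and decreasing. Since $G\ge0$, this prevents $q$ from reaching $0$ or $\sqrt3$. Thus $\mathcal G<0$ on $(0,r_c]$, which gives $G\tilde B<f^2\tilde A$. The second equation in \eqref{AB} now shows that $\Delta_f\tilde B>0$, and so $\tilde B'>0$.

For $r\ge r_c$ we have $G\le0$, so $\Delta_f\tilde B>0$ as long as $\tilde A,\tilde B>0$. To keep $\tilde A$ positive we compare it with $A_*=f^\mu r^{-m}$. By \eqref{lambda},
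\begin{align*}
r^2\Big(\frac{m^2}{r^2}+G+f^2-\frac{\Delta_fA_*}{A_*}\Big)
={}&m^2+r^2\big(\mu-\omega+(1-\mu)f^2\big)\\
&+(1+\mu)\lambda(2m-\mu\lambda).
\end{align*}
This is positive, because $\mu d<2m$. Therefore $rf^2(\tilde A'A_*-\tilde AA_*')$, which vanishes at the origin, increases as long as $\tilde A,\tilde B>0$. So $\tilde A/A_*$ increases, and the claim follows.

The Wronskian $r(\tilde h'\cdot h-\tilde h\cdot h')$ is constant and vanishes at the origin. Of the four solutions in Step 1, exactly one has nonzero Wronskian with $h$, namely the growing one. Hence $\tilde h$ has no component along it, and $\tilde h\to0$ at infinity. This contradicts the claim.
\end{proof}

The next statement is contained in \cite{PLMWY}. We give a proof so that our results for $|d_k|\le2$ do not depend on that paper.

\begin{lemma}\label{two}
For $d=2$ the form $Q_2$ has index one and trivial kernel.
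\end{lemma}

This is the only use that Proposition \ref{linear} makes of nondegeneracy when $d=2$.

\begin{proof}
1. Write $x=r^2$. For $g=x(x^2+4x+q)^{-1/2}$ a computation gives
\[
\frac{x}{g}\Big(\Delta g-\frac4xg+(1-g^2)g\Big)=\frac{(q-24)x^3-(8q+48)x^2+q(q-24)x}{(x^2+4x+q)^2}.
\]
The right side is positive for $q=64$ and negative for $q=4$. The maximum principle, applied to the smooth function $g/f$, which tends to $1$, yields
\[
\frac{x^2}{x^2+4x+64}\le f^2\le\frac{x^2}{(x+2)^2}.
\]
Take $h=(0,(x+2)^{-1})$. The upper bound, which is not an identity, gives $Q_2(h)<\frac1{12}-\frac1{12}=0$.

2. It now suffices to show that $Q_2(h)>0$ whenever $h\ne0$ and $h_2(\sqrt5)=0$. Since $-\Delta+4/x-1+f^2\ge0$, this is clear if $h_2=0$. Otherwise, minimizing $12|h_1|^2/x+f^2|h_1+h_2|^2$ over $h_1$ gives
\[
Q_2(h)\ge\int_0^\infty\Big(|h_2'|^2+\Big(f^2-1+\frac{12f^2}{12+xf^2}\Big)|h_2|^2\Big)r\,dr .
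\]
The part $x<5$ is positive definite, because the first Dirichlet eigenvalue of the unit disc exceeds $5$. With $B=h_2/f$ and $s=\log r$, the part $x>5$ equals
\[
\int f^2\Big(|B_s|^2+\frac{8(xf^2-6)}{12+xf^2}|B|^2\Big)ds .
\]
The coefficient of $|B|^2$ is at least $-4$, and it is positive for $x\ge12$. The range $5<x<12$ has $s$-length $\ell$ with $e^{4\ell}=5.76$. On it, $\lambda<2$ and the Cauchy--Schwarz inequality give
\[
\int f^2|B|^2ds\le\frac{e^{4\ell}-1-4\ell}{16}\int f^2|B_s|^2ds .
\]
The constant is less than $\frac14$, which finishes the proof.
\end{proof}

\section{Concentration and coercivity}

From now on the degrees $d_k$ are nondegenerate and $a$ ranges over a compact set $K$ of configurations. Constants may depend on $K$ and on the degrees. We abbreviate $D=D(u;a,\gamma)$.

\begin{lemma}\label{basic}
Let $D\le1$ and let $\e$ be small. Then for $2\le R\le c/\e$, $\beta>0$ and $p=1,2,3$,
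\[
\|w_k\|_{H^1(B_R)}\le CR^C(D+\e),\qquad \int e^{-\beta|y|}|w_k|^p\,dy\le C_\beta(D+\e)^p .
\]
Moreover $\psi$ has an extension to $\R^2$, still denoted by $\psi$, with
\[
F(\psi):=\int_{\R^2}|\nabla\psi|^2+\e^{-2}(1-|\psi|^2)^2\le C(D+\e)^2 .
\]
\end{lemma}

\begin{proof}
The factors of $U_a$ with $l\ne k$ are nearly constant near $a_k$. So for $1\le|y|\le c/\e$,
\begin{equation}
\psi(a_k+\e y)=\zeta_k\Big(1+\frac{w_k}{V_{d_k}}\Big)(1+\Gamma),\qquad |\Gamma|\le C\e|y|,\quad|\nabla\Gamma|\le C\e,
\label{psiw}
\end{equation}
where $\zeta_k$ is a constant of modulus one. In the variable $y$, the function $\psi-\zeta_k$ thus has norm at most $C(D+\e)$ in $H^1(B_2\setminus B_1)$. We extend it into $B_1$ by a fixed extension operator, and the bound on $F$ follows from Sobolev's inequality.

Poincar\'e's inequality on $B_R\setminus B_1$ gives the first estimate. The weighted estimate follows from it on $|y|\le c/\e$. The remaining region contributes an exponentially small amount, since $w_k$ is bounded in $L^4$ on every unit disc.
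\end{proof}

Let $\Pi(z)=z/\max(|z|,\frac12)$ and $\tilde j=j(\Pi(\psi))$. The next lemma is a small energy version of the Jacobian estimate of Jerrard and Soner \cite{JSo}.

\begin{lemma}\label{small}
There is $e_0>0$ with the following property. Suppose that $F=F(\psi)\le e_0$ and that $\psi\to1$ uniformly at infinity. Then
\[
\|\tilde j\|_{L^2}^2\le CF,\qquad\|j(\psi)-\tilde j\|_{L^1}\le C\e F,
\]
and for every Lipschitz function $\Phi$ with $|\nabla\Phi|=O(1/|x|)$ at infinity,
\[
\Big|\lim_{R\to\infty}\int_{B_R}\nabla^\perp\Phi\cdot\tilde j\Big|\le C\e F\|\nabla\Phi\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}
The first two bounds follow from $|\tilde j|\le2|\nabla\psi|$ and $|j(\psi)-\tilde j|\le C\big|1-|\psi|^2\big|\,|\nabla\psi|$.

Outside a large disc, $\tilde j$ is the gradient of a phase that tends to zero. The boundary term at infinity therefore vanishes, and the limit equals $-2\int\Phi\,J\Pi(\psi)$.

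By averaging over translations, choose a square grid of mesh $\e$ on which the line integral of the integrand of $F$ is at most $2F/\e$. If $e_0$ is small, then $|\psi|\ge\frac12$ on every edge. On each cell, $\int J\Pi(\psi)$ is then an integer multiple of $\pi$. It is also at most $Ce_0$ in modulus, so it is zero. We may thus subtract from $\Phi$ its mean on each cell, and the last bound follows.
\end{proof}

Fix a radial cutoff $\chi\in C_c^\infty(B_1)$ with $\chi\ge0$ and $\chi\not\equiv0$. We attach to $(u,a,\gamma)$ a vector $z=(z^0,z^+,z^-)$ as follows. The component $z^0$ lists the numbers
\[
\int\chi\,w_k\cdot Z,\qquad Z\in\{iV_{d_k},\partial_1V_{d_k},\partial_2V_{d_k}\},\quad k=1,\dots,n.
\]
The component $z^\pm$ lists the linear functionals $\{w_k,\cdot\}$ on the spaces $Y^\mp_{d_k}$. By Lemma \ref{basic}, $|z|\le C(D+\e)$.

\begin{proposition}\label{coercive}
There are $\delta_0>0$ and $C$ such that, whenever $\e\le\delta_0$ and $D\le\delta_0$,
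\[
C^{-1}D^2-C|z|^2-C\sqrt\e\le E(u)-E(U_a)\le CD^2+C\sqrt\e .
\]
\end{proposition}

\begin{proof}
1. In the $k$-th core write $V=V_{d_k}$ and $w=w_k$. Since $V$ is stationary,
\begin{align*}
\int_{B_\e(a_k)}e_\e(u)-e_\e(U_a)={}&\frac12\int_{B_1}|\nabla w|^2-(1-f^2)|w|^2+\frac12(2V\cdot w+|w|^2)^2\\
&+\int_{\partial B_1}\partial_rV\cdot w+O(\e).
\end{align*}
In $\Omega$, put $s=|\psi|^2-1$. Expanding $u=\rho H_a\psi$ gives
\begin{align*}
e_\e(u)-e_\e(U_a)={}&\frac12\rho^2|\nabla\psi|^2+\frac{\rho^4s^2}{4\e^2}+\rho^2v\cdot j(\psi)\\
&+\frac12\dv(s\rho\nabla\rho)+\frac12s\rho\,\mathcal R,
\end{align*}
where $\mathcal R=-\Delta\rho+|v|^2\rho-\e^{-2}(1-\rho^2)\rho$.

Each $f_k$ solves the profile equation, so only interaction terms remain in $\mathcal R$, and $|\mathcal R|\le C\sum_{k\ne l}(r_kr_l)^{-1}$. As $\|s\|_{L^2(\Omega)}\le\e D$, the last term integrates to $O(\e|\log\e|^{1/2})$. The divergence contributes, for each $k$,
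\[
-\frac{\lambda(1)}2\int_{\partial B_1}(2V\cdot w+|w|^2)+O(\e),
\]
whose linear part cancels the boundary term from the core. Therefore
\begin{equation}
\begin{split}
2\big(E(u)-E(U_a)\big)={}&\sum_k\mathcal C_k(w_k)+\int_\Omega\Big(\rho^2|\nabla\psi|^2+\frac{\rho^4s^2}{2\e^2}\Big)\\
&+2\mathcal M+O(\sqrt\e).
\end{split}
\label{expand}
\end{equation}
Here $\mathcal M=\lim_{R\to\infty}\int_{\Omega\cap B_R}\rho^2v\cdot j(\psi)$ and
\[
\mathcal C_k(w)=\int_{B_1}|\nabla w|^2-(1-f^2)|w|^2+\frac12(2V\cdot w+|w|^2)^2\;-\lambda(1)\int_{\partial B_1}|w|^2 .
\]

2. We next localize $\mathcal M$. Take $\delta_0$ so small that $F(\psi)\le e_0$, and fix $L\ge1$. Write
\[
1_\Omega\,\rho^2v=\sum_k1_{\{\e<r_k<L\e\}}f_k^2v_k+\sum_k1_{\{r_k>L\e\}}f_k^2v_k+\mathcal E .
\]
We have $|\mathcal E|\le C\sum_{k\ne l}1_{\{r_k>\e\}}r_k^{-1}\e^2(\e^2+r_l^2)^{-1}$. So $\|\mathcal E\|_{L^2}\le C\e$ and $\|\mathcal E\|_{L^\infty}\le C$, and by Lemma \ref{small} this term contributes $O(\e)$.

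The second sum is $\nabla^\perp\Phi$ for a sum $\Phi$ of radial functions, with $\|\nabla\Phi\|_{L^\infty}\le C/(L\e)$. By Lemma \ref{small} it contributes $O((D+\e)^2/L)$.

In the first sum we use \eqref{psiw} with $\phi_k=w_k/V_{d_k}$. We have $j(1+\phi_k)=\nabla\Im\phi_k+j(\phi_k)$, and the gradient integrates to zero around circles. Thus
\begin{equation}
\mathcal M=\sum_k\int_{1<|y|<L}\frac{2d_kf_{d_k}^2}{|y|^2}\Re\phi_k\;\partial_\theta\Im\phi_k+O(D^2/L)+O_L(\e).
\label{M}
\end{equation}
Taking $L=1$, we conclude from \eqref{expand} that
\begin{equation}
|E(u)-E(U_a)|\le CD^2+C\sqrt\e .
\label{crude}
\end{equation}

3. Suppose the lower bound fails. Then there is a sequence indexed by $N$, along which $\e\le1/N$, $D\le1/N$ and
\begin{equation}
E(u)-E(U_a)<D^2/N-N|z|^2-N\sqrt\e .
\label{contra}
\end{equation}
By \eqref{crude}, $|z|^2+\sqrt\e=o(D^2)$. By Lemma \ref{basic} we may assume that $w_k/D\rightharpoonup\hat w_k$ in $H^1_{\rm loc}(\R^2)$. The convergence is strong in $L^p_{\rm loc}$ for $p<\infty$ and in $L^2(\partial B_1)$. The weighted bound in that lemma shows that $\hat w_k$ satisfies all the orthogonality conditions encoded by $z=0$.

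Let $\hat\phi_k=\hat w_k/V_{d_k}$. By \eqref{psiw}, on bounded subsets of $\{|y|>1\}$,
\[
\bar\zeta_k\nabla_y\psi/D\rightharpoonup\nabla\hat\phi_k,\qquad s/D\rightharpoonup2\Re\hat\phi_k .
\]
In particular $\hat w_k\in\cX$. Divide \eqref{expand} by $D^2$ and use \eqref{M}, \eqref{contra} and lower semicontinuity. Letting $N\to\infty$ and then $L\to\infty$, we obtain $\sum_k\cQ(\hat w_k)\le0$.

By Proposition \ref{linear}(iii) and the conditions coming from $z^0$, each $\cQ(\hat w_k)$ is positive unless $\hat w_k=0$. So every $\hat w_k$ vanishes. It follows that $\mathcal M$, the negative terms in $\mathcal C_k$, and $\|w_k\|_{L^2(B_2)}^2$ are all $o(D^2)$. The remaining terms in \eqref{expand} are at least $cD^2-o(D^2)$, because $\rho\ge c$ on $\Omega$. This contradicts \eqref{contra}.
\end{proof}

We also record that the vorticity concentrates. On $\Omega$ we have $j(u)=|u|^2v+\rho^2j(\psi)$. If $D\le\delta_0$, then
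\begin{equation}
\big\||u|^2-1\big\|_{L^2}+\|\rho^2-1\|_{L^2}\le C\e,
\label{mod}
\end{equation}
and $|j(u)|+|v|+|\tilde j|$ has integral $O(\e)$ over the cores. Hence Lemma \ref{small} gives
\begin{equation}
\|j(u)-v-\tilde j\|_{L^1(B_R)}\le C_R\sqrt\e ,
\label{current}
\end{equation}
and, for $\eta\in C_c^1(B_R)$,
\begin{equation}
\Big|\int\eta\,Ju-\pi\sum_kd_k\eta(a_k)\Big|\le C_R\sqrt\e\,\|\nabla\eta\|_{L^\infty}.
\label{conc}
\end{equation}

\section{Vortex paths}

Fix a solution $b$ of \eqref{ode} on $[0,T]$. Choose $r_0>0$ with $|b_k(t)-b_l(t)|\ge4r_0$ for all $t$ and all $k\ne l$. We take for $K$ the set of configurations within distance $r_0$ of the trajectory of $b$.

\begin{proposition}\label{paths}
Let $u$ solve $GP_\e$ in $\cU$, and let $a(t)$ and $\gamma(t)$ be continuous on $[0,\tau]\subset[0,T]$. Suppose that $D(t):=D(u(t);a(t),\gamma(t))\le\delta_0$ and $|a(t)-b(t)|\le r_0/2$ on this interval. Then for $t\le\tau$,
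\[
\Big|a_k(t)-a_k(0)-\int_0^t\cK_k(a)\,dt'\Big|\le C\int_0^tD^2\,dt'+o(1).
\]
Here $o(1)\to0$ as $\e\to0$, uniformly over all such $u,a,\gamma,\tau,t$.
\end{proposition}

\begin{proof}
1. Fix a unit vector $\nu$ and a cutoff $\chi_0\in C_c^\infty(B_{2r_0})$ equal to $1$ on $B_{r_0}$. Use
\[
\eta(x,t)=\nu\cdot(x-b_k(t))\,\chi_0(x-b_k(t))
\]
in \eqref{jac}. By \eqref{conc} the terms involving $b_k$ cancel, and
\begin{equation}
\pi d_k\,\nu\cdot\big(a_k(t_2)-a_k(t_1)\big)=-\int_{t_1}^{t_2}\!\!\int\nabla X:(\nabla u\otimes\nabla u)+O(\sqrt\e).
\label{move}
\end{equation}
The support of $\nabla X$ stays at distance at least $r_0/2$ from every $a_l$. There $|\rho-1|+|\nabla\rho|\le C\e^2$, and so
\[
\nabla u\otimes\nabla u=v\otimes v+v\otimes\tilde j+\tilde j\otimes v+\nabla\psi\otimes\nabla\psi
\]
up to an error that is $O(\e)$ in $L^1$. By \eqref{force}, the first term produces $\cK_k(a)$. The last term contributes at most $C\int D^2\,dt$. The right side of \eqref{move} is also bounded by $C|t_2-t_1|+C\sqrt\e$, so that
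\begin{equation}
|a(t_2)-a(t_1)|\le C|t_2-t_1|+C\sqrt\e .
\label{lip}
\end{equation}

2. It remains to show that the terms linear in $\tilde j$ are $o(1)$ after integration in time. Consider any sequence of solutions with $\e\to0$, and times $t_\e\le\tau_\e$. Pass to a subsequence along which $t_\e\to\bar t$ and $1_{\{t<t_\e\}}\tilde j\rightharpoonup\bar j$ in $L^2(\R^2\times(0,T))$. By \eqref{lip} we may also assume that the paths $a$, extended as constants beyond $t_\e$, converge uniformly. Then the coefficient $(\nabla X+\nabla X^T)v$ of $\tilde j$ converges uniformly, and it suffices to prove that $\bar j=0$.

On $\R^2\times(0,\bar t)$, Lemma \ref{small} gives $\curl\bar j=0$. Since $\dv v=0$, the relations \eqref{mass}, \eqref{mod} and \eqref{current} give $\dv\bar j=0$. For almost every $t$, the field $\bar j(\cdot,t)$ is thus harmonic and square integrable on $\R^2$. Hence it vanishes.
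\end{proof}

\section{Vortex dynamics}

For a nondegenerate degree $d$, let
\[
\mathcal H_d=\{\chi\,i\varphi:\varphi\in Y_d^-\}\subset C_c^\infty(B_1).
\]
This real vector space depends only on $d$ and $\chi$. Its dimension is the Morse index of $V_d$, which is $0$ for $|d|=1$ and $2$ for $|d|=2$. We can now state the main result.

\begin{theorem}\label{main}
Let $d_1,\dots,d_n$ be nondegenerate degrees, for instance any nonzero integers with $|d_k|\le3$. Let $b$ solve \eqref{ode} on $[0,T]$, with $b(0)=\alpha$. Suppose that $\phi^\e\in U_\alpha+H^2$ and $\gamma^\e_0\in\R^n$ satisfy $D(\phi^\e;\alpha,\gamma_0^\e)\to0$; for instance, $\phi^\e=U_\alpha$.

Then there are $h_k^\e\in\mathcal H_{d_k}$, with $h_k^\e\to0$, such that the solution $u^\e$ of $GP_\e$ with
\begin{equation}
u^\e(x,0)=\phi^\e(x)+\sum_ke^{i\gamma^\e_{0,k}}\,h_k^\e\Big(\frac{x-\alpha_k}\e\Big)
\label{data}
\end{equation}
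has the following property. For small $\e$ there are $C^1$ functions $a^\e(t)$ and $\gamma^\e(t)$ with
\begin{equation}
\sup_{0\le t\le T}\Big(|a^\e(t)-b(t)|+D\big(u^\e(t);a^\e(t),\gamma^\e(t)\big)\Big)\to0 .
\label{goal}
\end{equation}
In particular, for $t\in[0,T]$:

(i) $Ju^\e(t)\to\pi\sum_kd_k\delta_{b_k(t)}$ against $C_c^1$ test functions, uniformly in $t$.

(ii) $e^{-i\gamma_k^\e(t)}u^\e(a_k^\e(t)+\e\,\cdot\,,t)\to V_{d_k}$ in $H^1_{\rm loc}(\R^2)$, uniformly in $t$.

(iii) $\min_{|\zeta|=1}\|u^\e(t)-\zeta H_{b(t)}\|_{H^1(O)}\to0$ for every bounded open set $O$ whose closure contains none of the points $b_k(t)$.

(iv) $E(u^\e)=\sum_k(\pi d_k^2|\log\e|+c_{d_k})+W(\alpha)+o(1)$.
\end{theorem}

\begin{remark}
By (ii), the $k$-th vortex is a single core of degree $d_k$, and not a cluster of unit vortices whose separation is large compared with $\e$.
\end{remark}

\begin{remark}
The corrections $h_k^\e$ are found by a topological argument and depend on $T$. We make no assertion about their uniqueness, or about the solution with uncorrected data. Nor does the proof cover degenerate degrees, if any exist: a zero mode would be controlled neither by the energy nor by shooting.
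\end{remark}

\begin{proof}
We use small constants $\kappa\ll\delta\le\min(\delta_0,r_0/2)$, chosen below. The constants $C$ do not depend on $\kappa$, $\delta$ or $\e$. The symbol $o(1)$ refers to $\e\to0$ with $\kappa$ fixed, and is uniform in the parameter $p$ introduced in Step 1.

1. \emph{A family of data.} Let $\tau_s=t/\e^2$ be the fast time, and let a prime denote $d/d\tau_s$. For $\varphi\in Y^-_{d_k}$ we have
\[
\frac{d}{d\tau_s}\{w,\varphi\}=-\{w,\cA\varphi\}\quad\text{when }w'=\cA w,
\]
and the same holds for $\varphi\in Y^+_{d_k}$. So the linearized flow acts on $z^\pm$ by matrices $\Lambda^\pm$ with spectrum in $\{\pm\Re>0\}$. Choose inner products for which
\[
\pm\Lambda^\pm z\cdot z\ge c|z|^2 .
\]

If $\varphi\in Y_{d_k}^-$ is nonzero, then $\{\chi i\varphi,\varphi\}=\int\chi|\varphi|^2>0$ by analyticity. The effect of $h_k$ on the components of $z^+$ at the other vortices is exponentially small. So the affine map that takes $(h_k)$ to the value of $z^+$ for the data \eqref{data}, computed with parameters $(\alpha,\gamma_0^\e)$, has a uniformly Lipschitz inverse.

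For $|p|\le\kappa$, let $u$ be the solution whose data \eqref{data} satisfy $z^+(0)=p$. Then
\begin{equation}
\sum_k|h_k|+D(0)+|z(0)|\le C\kappa+o(1).
\label{start}
\end{equation}

2. \emph{Modulation.} Let $a(t)$ and $\gamma(t)$ be $C^1$, and put $\xi_k=a_k/\e$. With $V=V_{d_k}$, the function $w=w_k$ satisfies the exact equation
\begin{equation}
w'=\cA w-i\mathcal N(w)+\xi_k'\cdot\nabla(V+w)-i\gamma_k'(V+w),
\label{w}
\end{equation}
where $\mathcal N(w)=|w|^2V+(2V\cdot w+|w|^2)w$.

We define $(a,\gamma)$ by requiring that $(a,\gamma)(0)=(\alpha,\gamma_0^\e)$ and that $z^0$ be constant in time. Testing \eqref{w} against the three functions $\chi Z$ gives a linear system for $(\xi_k',\gamma_k')$. Up to signs, its matrix is the Gram matrix of the $Z$'s with weight $\chi$, plus $O(D)$. Its right side is $O(D)$.

All derivatives can be moved onto the test functions. So this is an ODE for $(a,\gamma)$ that is smooth in the unknowns and continuous in $(t,p)$. If $\delta$ is small, it can be solved as long as $D<2\delta$, the solution depends continuously on $p$, and
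\[
|\xi'|+|\gamma'|\le CD .
\]
Now pair \eqref{w} with the elements of $Y^\mp_{d_k}$. The terms containing $\nabla V$ and $iV$ drop out by Proposition \ref{linear}(i). Lemma \ref{basic} bounds the others, and we find
\begin{equation}
(z^\pm)'=\Lambda^\pm z^\pm+O(D^2+\e^2).
\label{z}
\end{equation}

3. \emph{An estimate up to the exit time.} Let $\tau(p)$ be the largest $\tau\le T$ such that
\[
|z^+|\le\kappa,\qquad D\le\delta,\qquad|a-b|\le\delta\qquad\text{on }[0,\tau].
\]
For $t\le\tau(p)$, put $N(t)=\sup_{[0,t]}D^2$ and $\mathcal Z(t)=\sup_{[0,t]}|a-b|$. We claim that
\begin{equation}
N(t)+\mathcal Z(t)\le C_*\kappa^2+o(1),
\label{claim}
\end{equation}
where $C_*$ does not depend on $\kappa$.

By \eqref{start} and \eqref{z}, $|z^-|\le C\kappa+CN+o(1)$. As $z^0$ is constant, it follows that $|z|^2\le C\kappa^2+CN^2+o(1)$.

The flow of $GP_\e$ conserves $E$, and \eqref{ode} conserves $W$. So \eqref{EU}, \eqref{start} and the upper bound in Proposition \ref{coercive} give
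\begin{align*}
E(u(t))-E(U_{a(t)})&\le C\kappa^2+W(b(t))-W(a(t))+o(1)\\
&\le C\kappa^2+C\mathcal Z(t)+o(1).
\end{align*}
The lower bound in Proposition \ref{coercive} then yields $N\le C(\kappa^2+\mathcal Z+N^2)+o(1)$. Since $N\le\delta^2$, we can fix $\delta$ so small that the term $CN^2$ is absorbed. Thus
\begin{equation}
N(t)\le C\kappa^2+C\mathcal Z(t)+o(1).
\label{N}
\end{equation}
On the other hand $\cK$ is Lipschitz near $b(t)$, and Proposition \ref{paths} gives
\[
\mathcal Z(t)\le C\int_0^t(\mathcal Z+N)\,dt'+o(1).
\]
Inserting \eqref{N} and applying Gronwall's inequality proves \eqref{claim}.

4. \emph{Shooting.} Take $\kappa$ small, and then $\e$ small depending on $\kappa$. By \eqref{claim}, the inequalities $D\le\delta$ and $|a-b|\le\delta$ are strict on $[0,\tau(p)]$. At any time in this interval at which $|z^+|=\kappa$, \eqref{z} and \eqref{claim} give
\begin{equation}
\tfrac12(|z^+|^2)'\ge c\kappa^2-C\kappa\big(C_*\kappa^2+o(1)\big)>0 .
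\label{exit}
\end{equation}

Suppose that $\tau(p)<T$ for every $p$ in the ball $|p|\le\kappa$. By \eqref{exit}, $\tau(p)$ is then the first time at which $|z^+|=\kappa$, and the sphere is crossed transversally. Hence $\tau$ is continuous, and it vanishes when $|p|=\kappa$. The map $p\mapsto z^+(\tau(p))$ is therefore a continuous retraction of the ball onto its boundary, which is impossible. So $\tau(p)=T$ for some $p$. (If there are no unstable modes, this already follows from \eqref{claim}.)

5. \emph{Conclusion.} For every small $\kappa$ and all $\e\le\e_0(\kappa)$ we have found data satisfying \eqref{start} for which \eqref{claim} holds on $[0,T]$. Letting $\kappa=\kappa(\e)\to0$ slowly gives \eqref{goal} and $h_k^\e\to0$.

Statement (i) follows from \eqref{conc}, and (ii) from Lemma \ref{basic}. For (iii), enlarge $O$ to a smooth connected set. By Poincar\'e's inequality, $\psi$ is $H^1$-close there to a constant of modulus one, while $U_{a^\e(t)}\to H_{b(t)}$ in $C^1$. Finally, (iv) follows from \eqref{EU} and \eqref{crude}.
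\end{proof}

For degrees $\pm1$, the limiting motion is determined by the initial Jacobian, the natural energy bound, and strong convergence of the data away from the vortices \cite{BJS}. The stationary solution $V_3(x/\e)$ satisfies the three initial conditions in the next theorem. The theorem therefore shows that such conditions do not determine the motion in degree three.

\begin{theorem}\label{burst}
There are solutions $u^\e$ of $GP_\e$ such that
\[
Ju^\e(0)\to3\pi\delta_0,\qquad E(u^\e)=9\pi|\log\e|+O(1),
\]
\[
u^\e(0)\to(x/|x|)^3\quad\text{in }H^1_{\rm loc}(\R^2\setminus\{0\}),
\]
while for every $t>0$
\[
Ju^\e(t)\to\pi\big(2\delta_{b_1(t)}+2\delta_{b_2(t)}-\delta_{b_3(t)}\big),
\]
where the three points $b_k(t)$ are distinct.
\end{theorem}

\begin{proof}
We use the classical self-similar motion of three point vortices; see \cite{MP}. Take the degrees $(2,2,-1)$ and, in complex notation,
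\[
\hat b=\tfrac13\big(-2-i\sqrt2,\ 4-i\sqrt2,\ 4-4i\sqrt2\big).
\]
A computation gives $\cK(\hat b)=\Lambda\hat b$ with $\Lambda=(\sqrt2+5i)/3$. So $b(t)=\varrho(t)\hat b$ solves \eqref{ode} for $t>0$ if $\dot\varrho=\Lambda/\bar\varrho$. We choose a solution with $|\varrho|^2=2t\Re\Lambda$. Since $\sum_{k\ne l}d_kd_l=0$, we have $W(b(t))=W(\hat b)$ for all $t>0$. Also $\sum_kd_k^2=9$.

For each integer $N$, apply Theorem \ref{main} to the trajectory $b(\cdot+1/N)$ on $[0,N]$, with $\phi^\e=U_{b(1/N)}$. Then let $N=N(\e)\to\infty$ sufficiently slowly. The statements about the Jacobian follow from (i), and the energy from (iv). Outside the cores the data equal $U_{b(1/N)}$, which converges to $(x/|x|)^3$ in $C^1_{\rm loc}(\R^2\setminus\{0\})$.
\end{proof}

\end{document}
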